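\documentclass[a4paper]{amsproc}
\usepackage{amssymb}
\usepackage{mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL}
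\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\title[Maass lifts to exceptional groups]{Maass lifts to the exceptional groups $E_6$, $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Muto, Narita and Pitale lifted Maass forms on $\SL_2$ to non-tempered cusp forms on $\GL_2$ over a definite quaternion algebra, and Wagh described these lifts by relations among their Fourier coefficients. We construct lifts of this kind from groups of higher rank: from $F_4$ to $E_8$ and to $E_7$, from $\Spin_7$ to $E_7$, and from $\SL_3$ to $E_6$. Every generic Maass cusp form which is tempered at infinity and of principal series type at the finite places has a non-zero cuspidal lift. The lift violates the Ramanujan conjecture at almost all primes and satisfies Maass relations. The main step is a fundamental lemma, for the full spherical Hecke algebra, between a relative trace formula and the Kuznetsov formula.
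\end{abstract}

\maketitle

\section{Introduction}

The generalized Ramanujan conjecture predicts that unitary cuspidal representations of $\GL_n$ are tempered at every place. The same statement fails for other reductive groups, and the counterexamples are expected to be lifts from smaller groups. The classical examples are the Saito--Kurokawa lifts, whose Fourier coefficients satisfy the relations of Maass \cite{Maass}. Ikeda \cite{Ike} extended this lifting to higher degree, and Kim and Yamauchi \cite{KY} to the tube domain of $E_7$.

Muto, Narita and Pitale \cite{MNP} found a real analytic example. They lifted Maass cusp forms to $\GL_2(B)$, where $B$ is the quaternion algebra of discriminant two. Wagh \cite{Wagh} showed that the cuspidal eigenforms in the image are those whose Fourier coefficients $A(\beta)$ depend only on local invariants of $\beta$ and obey a recurrence at each prime. The construction has since been extended to orthogonal groups of rank one \cite{LNP,NPW}.

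All these lifts start from $\SL_2$. The group $\SL_2(B)$ arises from $\SL_2$ when the root line is replaced by a composition algebra, and certain exceptional groups arise in the same way from split groups of higher rank. We ask whether cusp forms lift in these cases too. Let $C$ be a definite quaternion or octonion algebra over $\Q$. We consider the following pairs of simply connected groups over $\Q$, in which $G_0$ is split and $G$ is built from $C$.
\[
\begin{array}{c|c|c|c|c}
G_0 & G(\R) & \text{Tits index of } G & C & \text{relative roots}\\ \hline
\SL_3 & E_{6(-26)} & E_{6,2}^{28} & \text{octonion} & A_2\\
\Spin_7 & E_{7(-25)} & E_{7,3}^{28} & \text{octonion} & C_3\\
F_4 & E_{7(-5)} & E_{7,4}^{9} & \text{quaternion} & F_4\\
F_4 & E_{8(-24)} & E_{8,4}^{28} & \text{octonion} & F_4
\end{array}
\]
Let $P=MN$ be a minimal parabolic subgroup of $G$ over $\Q$. Let $M_0$ be the derived group of $M$, and $\rho_M$ half the sum of its positive roots. The torus $T_0=M/M_0$ is identified with a maximal torus of $G_0$, and $\widehat G_0$ is the connected centralizer in $\widehat G$ of the principal $\SL_2$ of $\widehat M$. Arthur's conjectures therefore predict a lifting along $\widehat G_0\times\SL_2\to\widehat G$, which sends a Satake parameter $t_p$ to $t_p\,p^{\rho_M}$. In the last row this is the embedding $F_4\times\mathrm{PGL}_2\subset F_4\times G_2\subset E_8$.

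Let $r$ be the rank of $G_0$. A homomorphism $\ell\colon N\to\Ga$ over $\Q$ is an element of $C\times C\times\Q^{r-2}$, and we call it non-degenerate if no component is zero. Its stabilizer $M_\ell$ in $M_0$ is then a form of $G_2$ or $\SL_2$. With $\psi$ the standard character of $\A/\Q$, put
\[
W_\ell(f,g)=\int_{N(\Q)\bs N(\A)}f(ng)\psi(\ell(n))\,dn .
\]

\begin{dfn}
An automorphic form $f$ on $G$ satisfies the \emph{Maass relations} if $W_\ell(f,mg)=W_\ell(f,g)$ for all non-degenerate $\ell$, all $m\in M_\ell(\A)$ and all $g\in G(\A)$.
\end{dfn}

This is the adelic form of the condition that a Fourier coefficient depends only on the genus of its index. Our main result is the following.

\begin{thm}\label{main}
Let $(G_0,G)$ be a pair in the table. Let $\sigma$ be a globally generic cuspidal representation of $G_0(\A)$, with Satake parameters $t_p$ and infinitesimal character $\nu_\infty$. Assume that $\sigma_p$ is a constituent of a principal series for every prime $p$. Then there is an irreducible subrepresentation $\Pi$ of $L^2(G(\Q)\bs G(\A))$ with the following properties.
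\begin{enumerate}
\item For almost all $p$ the Satake parameter of $\Pi_p$ is $t_p\,p^{\rho_M}$, so $\Pi_p$ is not tempered. The infinitesimal character of $\Pi_\infty$ is $\nu_\infty+\rho_M$.
\item If $\nu_\infty$ is purely imaginary, then $\Pi_\infty$ is tempered and $\Pi$ is cuspidal.
\item Some non-degenerate $W_\ell$ is non-zero on $\Pi$, and every automorphic form in $\Pi$ satisfies the Maass relations. Outside a fixed finite set of places, each non-degenerate $W_\ell$ is an Euler product whose factor at $p$ depends only on $\ell$ and $t_p$.
\end{enumerate}
\end{thm}

The hypothesis at the finite places holds for all forms of level one or of Iwahori level. It is used only in Proposition \ref{nonvanishing}. The hypothesis in (2) holds for Maass forms that are tempered at infinity. We do not prove the analogue of Wagh's converse, namely that every cuspidal eigenform satisfying the Maass relations is a lift.

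For the first row there is a local theta correspondence inside $E_8$, studied by Baki\'c, Gan and Savin \cite{BGS}. No dual pair is available for the other rows, and to our knowledge no lifting of cusp forms was known for them. The converse theorem used in \cite{MNP} is also unavailable.

We use a relative trace formula instead. In Section 2 we define a subgroup $R\subset G$ with an additive character. We compare the Fourier coefficients of the Poincar\'e series attached to $R$ with the Kuznetsov formula of $G_0$. The local terms are orbital integrals $O(a,h)$ for $G$ and Kloosterman integrals $O^0(a,h)$ for $G_0$. Let $b$ be the homomorphism of spherical Hecke algebras dual to $t\mapsto t\,p^{\rho_M}$.

\begin{thm}\label{FL}
For all sufficiently large primes $p$, all $a\in T_0(\Q_p)$ and all $h$ in the spherical Hecke algebra of $G(\Q_p)$, we have $O(a,h)=O^0(a,b(h))$.
\end{thm}

Comparisons of this type go back to Jacquet--Ye, Jacquet--Rallis, Friedberg--Jacquet and Mao--Rallis \cite{JY,JR,FJ,MR}. Mao, Wan and Zhang \cite{MWZ} conjectured them in general for split groups. Recently Mao and Wan \cite{MW} proved the fundamental lemma for the Shalika period on $\GL_{2n}$ by Fourier transform methods. Up to isogeny, that comparison includes the case of type $A_5$ in Proposition \ref{FLL} below.

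We first reduce Theorem \ref{FL} to a Levi subgroup. This step uses root exchange in the form of \cite{GGS}; see Wan \cite{Wan} for related work on non-tempered spherical varieties. For the Levi subgroup we follow Ng\^o \cite{Ngo} in moving the modulus over an affine line. We show that products of orbital integrals are Verdier self-dual, using the Whittaker sheaves of \cite{FGV} on Zastava spaces like those of \cite{FM,SW}. In place of a support theorem we use a mean square estimate, which comes from harmonic analysis, together with Katz's orthogonality relations \cite{Katz}. The global argument needs no general smooth transfer, because we can work with test functions supported on the open orbit.

Section 2 fixes notation. Section 3 contains the mean square estimate and Section 4 the self-duality. Theorem \ref{FL} is proved in Section 5. We compare the trace formulas in Section 6 and prove Theorem \ref{main} in Section 7.

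\section{Basic Notation}

\subsection{The groups}
The structure recalled in Sections 2.1 and 2.2 is read off from the Tits index and from the Jordan algebra $J$ of Hermitian $3\times3$ matrices over $C$; see \cite{Tits,SV}.

Two simple relative roots of $G$ have root space $C$, and $M$ acts on each of these spaces by similitudes of the norm. We call their indices \emph{double} and let $\gamma_i$ be the similitude factor. The other simple root spaces are lines. We call their indices \emph{single} and let $\gamma_i$ be the character by which $M$ acts. The simple coroots at the distinguished vertices map to a basis $\gamma_i^\vee$ of $X_*(T_0)$, and $(\gamma_i,\gamma_i^\vee)$ is the based root datum of $G_0$. We use this basis to identify $X_*(T_0)$ with $\Z^r$. We write $\omega_i$ for the dual basis, and $|d|=\sum d_i$.

Let $D\supset M$ be the Levi subgroup belonging to the double indices. Its derived group is the simply connected cover of the group preserving the cubic norm of $J$. Let $H\subset D^{\mathrm{der}}$ be the stabilizer of $1\in J$. It is the fixed group of an involution $\theta$, and has type $F_4$ or $C_3$. Let $U$ be the unipotent radical of the parabolic subgroup opposite to $DN$. Put
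\[
R=HU,\qquad X=R\bs G,
\]
and let $x_0$ be the base point of $X$. The set $RP$ is open and $R\cap P=M_0$. Hence $X^\circ=x_0P$ is open in $X$ and isomorphic to $T_0\times N$.

As an $H$-module, $U/[U,U]$ is $0$, $J$ or $J\oplus\Q$. The trace on $J$ plus the coordinate on $\Q$ defines a homomorphism $\chi\colon R\to\Ga$, trivial on $H$. We also define $\chi\colon N\to\Ga$. It is the trace on each of the two simple root spaces $C$, which we view as the entries $(1,2)$ and $(2,3)$ of a unipotent matrix. On a single root $\gamma$ it is normalized by
\begin{equation}\label{sign}
\chi(x_{\gamma}(s))=s,\qquad \chi(x_{-\gamma}(s))=-s,
\end{equation}
where $x_{\pm\gamma}$ are the root subgroups of a homomorphism from $\SL_2$.

Both $(N,\chi)$ and $(U,\chi)$ come from even $\mathfrak{sl}_2$-triples. That is, half the neutral element defines a grading $\g=\bigoplus\g_i$, the group has Lie algebra $\g_{\geq1}$, and $\chi$ is the pairing with the nilpotent member $\mathsf f\in\g_{-1}$. In particular $\operatorname{ad}\mathsf f$ is injective on $\g_{\geq1}$. For $N$, the element $\mathsf f$ is regular in the group $L$ defined below. For $U\neq1$ it is regular in a subgroup of type $3A_1$ or $D_4$.

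For $G_0$ we take the Borel subgroup $T_0N_0$, put $R=N_0^-$, and define $\chi$ by \eqref{sign} for every simple root.

\subsection{A split Levi subgroup}
Work over a field that splits $C$, of characteristic zero or large. The principal $\SL_2$ of $M_\chi$ is principal in $M_0$. Let $\mu=2\rho_M^\vee$ be its diagonal cocharacter and let $L$ be the centralizer of $\mu$ in $G$. A subscript $L$ denotes intersection with $L$. Passing to $L$ replaces $C$ by its split quadratic subalgebra, and $J$ by the algebra of all $3\times3$ matrices. This gives the following description.

The derived group of $L$ is simply connected of type $A_2\times A_2$, $A_5$ or $E_6$. The group $T=M_L$ is a maximal torus and $TN_L$ is a Borel subgroup. The indices $i$ are the orbits of the diagram involution $\alpha\mapsto\alpha'$, and $\gamma_i$ is $\alpha+\alpha'$ or $\alpha$ according as $i$ is double or single. The projection $T\to T_0$ is written $\lambda\mapsto\bar\lambda$ on cocharacters. It sends $\alpha^\vee$ and $\alpha'^\vee$ to $\gamma_i^\vee$, and its kernel $T_H$ is a maximal torus of $H$. We have $D_L^{\mathrm{der}}=\SL_3\times\SL_3$, acting on matrices by $x\mapsto{}^tg_1xg_2$, and $H_L$ is generated by $T_H$ and the stabilizer $\SL_3$ of $1$. We choose one coroot in each orbit, and so regard $T_0$ as a subtorus of $T\cap L^{\mathrm{der}}$. Multiplication $R_L\times T_0\times N_L\to L$ is an open immersion.

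All these data have models over $\Z$ with finitely many primes inverted. We discard those primes, and finitely many more when necessary.

\subsection{Orbital integrals}
Let $F$ be a local field with additive character $\psi$. The variety $\ker\chi\bs G$ is a $\Ga$-torsor over $X$, and it is trivialized over $X^\circ$ by the $P$-orbit of the base point. A \emph{test function} is a smooth $\psi$-equivariant function $\Phi$ on the $F$-points of this torsor, with compact support in $X(F)$. On the orbit of $x_0$ it is a function on $G(F)$ with $\Phi(rg)=\psi(\chi(r))\Phi(g)$. With $\delta$ the modulus character of $P$, put
\[
O(a,\Phi)=\delta^{1/2}(a)\int_{N(F)}\Phi(an)\psi(\chi(n))\,dn,\qquad a\in T_0(F).
\]
The integrand has compact support, since $X$ is quasi-affine and $N$-orbits are therefore closed. We call $\Phi$ \emph{regular} if it is supported in $X^\circ$. Every element of $C_c^\infty(T_0(F))$ is the orbital integral of a regular test function.

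Now let $F$ be non-archimedean, with ring of integers $\oo$, uniformizer $\varpi$ and residue field of order $q$. Let $\psi$ have conductor $\oo$, let $K=G(\oo)$, and give all groups of integral points volume one. For a subgroup $E$ with character $\chi$, let $w_E$ be the function supported on $E(F)K$ with $w_E(ek)=\psi(\chi(e))$. The spherical Hecke algebra acts by $(h\Phi)(g)=\int\Phi(gx)h(x)\,dx$, and we set
\begin{equation}\label{Oh}
O(a,h)=O(a,hw_R)=\delta^{1/2}(a)\int w_R(ag)\,(w_N*h)(g)\,dg .
\end{equation}
We write $h_\lambda$ for the Hecke function whose Satake transform is the irreducible character of highest weight $\lambda$. The same definitions apply to $L$ and to $G_0$. We use the symbol $O^0$ for $G_0$.

\section{Orbital integrals over large residue fields}

In Sections 3, 4, 5.1 and 5.2 we work with $L$ and drop the subscript. Sections 3 and 4 apply equally to $G_0$, with $D=T=T_0$, $H=1$ and all indices regarded as single. We normalize the invariant measure on $X(F)$ to be $\delta(a)\,da\,dn$ on $X^\circ(F)$.

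Let $P_i$ be the standard parabolic subgroup whose Levi factor has the simple roots in the orbit $i$.

\begin{lem}\label{Q}
The function $Q_i(x_0an)=\omega_i(a)$ is regular on $X$. The set $X^\circ$ is defined by $Q_j\neq0$ for all $j$, and $x_0P_i$ is defined by $Q_j\neq0$ for $j\neq i$. Moreover $\|w_R\|^2=1+r/q+O(q^{-2})$.
\end{lem}

\begin{proof}
Consider the module of highest weight $\omega_i$, with highest vector $v_i$. Its $U$-coinvariants form a $D$-module which is a line or the space of $3\times3$ matrices. So they carry an $H$-invariant functional $v_i^*$, and $Q_i(x_0g)=v_i^*(gv_i)$.

Write $x=x_0dwb$, with $d\in D$, $b\in TN$ and $w$ minimal in $W_Dw$. If $Q_j(x)\neq0$, then $w\omega_j$ is a $D$-dominant weight of the coinvariants, so it equals $\omega_j$. If this holds for all $j\neq i$, then $w\in P_i$, and if it holds for all $j$, then $w=1$. The two descriptions now follow from the Gauss decomposition in $\SL_3$.

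The variety $x_0P_i$ is the product of the unipotent radical of $P_i$, a torus, and either $\Aff^2\smallsetminus\{0\}$ or $\SL_2$. It therefore has $1+1/q$ times as many points as $X^\circ$ over the residue field. Every prime divisor in $X\smallsetminus X^\circ$ is moved by some $P_i$, so it meets $x_0P_i$. Hence the complement of $\bigcup x_0P_i$ has codimension at least two. Since $X(\oo)=x_0K$, the last assertion follows.
\end{proof}

The Casselman--Shalika formula \cite{CS} says that $w_N*h_\lambda$ is supported on $N(F)\varpi^\lambda K$, with value $\delta^{1/2}(\varpi^\lambda)$ at $\varpi^\lambda$. Thus
\begin{equation}\label{CS}
O(a,h_\lambda)=\delta^{1/2}(a\varpi^\lambda)\int_{N(F)}w_R(a\varpi^\lambda n)\,\psi(\chi(\varpi^\lambda n\varpi^{-\lambda}))\,dn .
\end{equation}

\begin{lem}\label{small}
Put $d=\val a+\bar\lambda$. Then $O(a,h_\lambda)$ vanishes unless $d\in\N^r$, and it equals $1$ if $d=0$. It depends on the unit part of $a$ only modulo a power of $\varpi$ determined by $d$. If $\val a=\gamma_i^\vee$, then
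\begin{equation}\label{Kl}
O(a,1)=q^{-1}\sum_{x\in\varpi^{-1}\oo^\times/\oo}\psi\Big(x-\frac{1}{\gamma_i(a)x}\Big).
\end{equation}
\end{lem}

\begin{proof}
The first two assertions follow from \eqref{CS} and Lemma \ref{Q}. For the third, let $\alpha$ lie in the orbit $i$. The product of $Q_i$ with the $\alpha$-coordinate of $n$ is the derivative of $Q_i$ along $-\alpha$, so it is regular on $X$. This bounds the poles of the simple root coordinates in \eqref{CS}.

If $\val a=\gamma_i^\vee$, Lemma \ref{Q} reduces the integral to the Levi factor of $P_i$. For single $i$ we get the usual computation in $\SL_2$, with the sign \eqref{sign}. For double $i$ we integrate $\psi(x+y)$ over the set where
\[
\begin{bmatrix}a_1&a_1y\\ a_1x&a_1xy+a_2\end{bmatrix}
\]
is integral. Here $\val a_1=-\val a_2=1$ and $a_1/a_2=\gamma_i(a)$. This gives \eqref{Kl}.
\end{proof}

\begin{lem}\label{Cartan}
The group $L(F)$ is the union of the sets $R(F)\varpi^{-\nu}K$, where $\nu\in\Z^r$ and $\langle\gamma_i,\nu\rangle\geq0$ for double $i$. If $\nu$ is not dominant, then $\chi$ takes non-integral values on $U(F)\cap\varpi^{-\nu}K\varpi^\nu$. If $\nu$ is dominant, the set supports a $K$-invariant test function $\Phi_\nu$ with $\Phi_\nu(\varpi^{-\nu})=\delta^{1/2}(\varpi^\nu)$. In that case $x_0\varpi^{-\nu}T(\oo)N(\oo)$ has relative measure $1-O(q^{-1})$ in $x_0\varpi^{-\nu}K$.
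\end{lem}

\begin{proof}
Use $L(F)=U(F)D(F)K$ and elementary divisors for $3\times3$ matrices. The roots of $U$ on which $\chi$ is non-zero are sums of the $-\gamma_j$, and they include $-\gamma_i$ for every single $i$. This gives the condition on $\nu$. For the last assertion, all but a proportion $O(q^{-1})$ of $K$ lies in $U(\oo)D(\oo)N(\oo)$, and $\varpi^{-\nu}$ normalizes $U$. In a double coset of $\SL_3(\oo)$, all but a proportion $O(q^{-1})$ of the matrices have corner minors of the least possible valuation. These matrices have integral unipotent Gauss factors.
\end{proof}

Fix a finite field $k$ of large characteristic. Let $F=k'((\varpi))$, where $k'/k$ has degree $\kappa$, and let $\psi$ be the trace of the residue followed by a fixed additive character of $k$. The following estimates are for $\kappa\to\infty$.

\begin{prop}\label{L2}
\begin{enumerate}
\item The integral of $|O(a,1)|^2$ over $|\val a|\geq2$ is $o(q^{-1})$.
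\item Fix $\lambda$, and let $\nu$ run over the dominant elements of $\bar\lambda-\N^r$. There are functions $m_\nu(\kappa)$, each an integral combination of powers $\zeta^\kappa$ with $|\zeta|=1$, such that
\[
O(a,h_\lambda)=\sum_\nu m_\nu(\kappa)\,1_{\val a=-\nu}+o(1)\quad\text{in }L^2(T_0(F)).
\]
We have $m_{\bar\lambda}=1$. For $G_0$ the other $m_\nu$ vanish.
\end{enumerate}
\end{prop}

\begin{proof}
The representation $L^2(X)$ is parabolically induced from $L^2(H\bs D)$. The latter is tempered, since $L^2(\SL_3)$ is tempered for $\SL_3\times\SL_3$. So $L^2(X)$ is tempered. The same holds for the $\psi$-twisted space, whose matrix coefficients are dominated by those of $L^2(X)$.

Let $\Phi$ be $K$-invariant and let $N_1\subset N(F)$ be a compact open subgroup. Then
\[
\int_{N_1}\langle n\Phi,\Phi\rangle\psi(\chi(n))\,dn=\int_{T_0(F)}\delta(a)\sum_{n_1\in N(F)/N_1}\Big|\int_{n_1N_1}\Phi(an)\psi(\chi(n))\,dn\Big|^2da .
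\]
Replace the matrix coefficient on the left by the spherical function with parameter $t$. For $N_1$ large, independently of $t$, the integral is then
\[
\frac{\prod_\alpha(1-q^{-1}\alpha^\vee(t))}{\sum_{w}q^{-\operatorname{length}(w)}},
\]
with the product over all roots. This is shown in \cite[\S2]{LM}. The proof for principal series uses only \cite{CS} and holds in any characteristic. For tempered $t$ the quotient is $1-q^{-1}\tr\Ad(t)+O(q^{-2})$, where $\Ad$ is the action on the derived algebra of the dual group. Let $h_{\Ad}$ be the corresponding Hecke function. Fatou's lemma gives
\begin{equation}\label{Bessel}
\|O(\cdot,\Phi)\|^2\leq\|\Phi\|^2-q^{-1}\langle h_{\Ad}\Phi,\Phi\rangle+O(q^{-2})\|\Phi\|^2 .
\end{equation}

Take $\Phi=w_R$. The mean square of a Kloosterman sum is $q+O(1)$, so the range $|\val a|\leq1$ contributes $1+r/q+O(q^{-2})$ to the left side. By Lemma \ref{Q},
\begin{equation}\label{squeeze}
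0\leq q\int_{|\val a|\geq2}|O(a,1)|^2\,da\leq-(h_{\Ad}w_R)(1)+O(q^{-1}).
\end{equation}
The function $h_{\Ad}$ is a combination of the functions $q^{-\langle\rho,\eta\rangle}1_{K\varpi^\eta K}$, with coefficients equal to $1$ or $O(q^{-1})$. The value $(1_{K\varpi^\eta K}w_R)(1)$ is an exponential sum over the constructible set $(R(F)K\cap K\varpi^\eta K)/K$. By temperedness this set has $O(q^{\langle\rho,\eta\rangle})$ points, so its dimension is at most $\langle\rho,\eta\rangle$. The leading term of the sum comes from the components of that dimension on which the Artin--Schreier sheaf is geometrically constant. Hence $(h_{\Ad}w_R)(1)=\sum_j\zeta_j^\kappa+o(1)$ for finitely many roots of unity $\zeta_j$. Let $\kappa$ run through multiples of their orders. Then \eqref{squeeze} shows that the sum is empty. This proves (1).

By Lemma \ref{Cartan}, $\|\Phi_\nu\|^2=1+O(q^{-1})$. For large $q$ the set $x_0\varpi^{-\nu}N(F)$ meets the support of $\Phi_\nu$ in only one $N(\oo)$-coset, since a second one would double the norm squared. So $O(a,\Phi_\nu)=1$ when $\val a=-\nu$. Then \eqref{Bessel} gives $O(a,\Phi_\nu)=1_{\val a=-\nu}+o(1)$ in $L^2$.

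Write $h_\lambda w_R=\sum c_\nu\Phi_\nu$. The poles of the $Q_i$ show that $\nu\in\bar\lambda-\N^r$. The $c_\nu$ are bounded, by temperedness. By the Grothendieck--Lefschetz formula they are integral combinations of $\kappa$-th powers of fixed numbers. Take for $m_\nu$ the terms of absolute value one. Lemma \ref{small} gives $m_{\bar\lambda}=1$. For $G_0$ the Casselman--Shalika formula gives $h_\lambda w_R=\Phi_\lambda$.
\end{proof}

\section{Self-duality}

Fix an isomorphism between $\C$ and the coefficient field of \'etale cohomology. Let $\cB$ be a variety over $k$. Consider a system of functions $\cF$ on the sets $\cB(k')$. We call it \emph{self-dual} if it is the trace function of a class in the Grothendieck group of mixed Weil complexes, and the Verdier dual of this class has trace function $\overline{\cF}$. This property is preserved by integral combinations, by multiplication by $\zeta^\kappa$ with $|\zeta|=1$, by restriction to open sets, and by extension by zero along closed immersions.

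Fix dominant coweights $\lambda_1,\lambda_2$ of $L$. Fix $e\in\Z^r$ with all $\langle\gamma_i,e\rangle$ large, and put $\mathbf d=e+\bar\lambda_1+\bar\lambda_2$. Let $\cB$ be the space of tuples $(x_1,x_2;A_1,\dots,A_r)$, where $x_j\in\Aff^1$ and $A_i(t)$ is a polynomial of degree exactly $\mathbf d_i$. To a point of $\cB(k')$ we attach
\[
a=\prod_i\gamma_i^\vee(A_i(t))\prod_j\bar\lambda_j(t-x_j)^{-1}\in T_0(k'(t)),
\]
and we put
\begin{equation}\label{F}
\cF=q^{-(r+2)/2}\prod_xO_x\Big(a,\prod_{j\colon x_j=x}h_{\lambda_j}\Big).
\end{equation}
Here $q=|k'|$, and $x$ runs over the closed points of $\Aff^1_{k'}$. The additive character at $x$ is defined by $\Res_x(\,\cdot\,dt)$.

\begin{prop}\label{selfdual}
The function $\cF$ is self-dual.
\end{prop}

\begin{proof}
Let $\xi$ be the sum of the positive coroots outside $D$. It is central in $D$, so it normalizes $R$ and acts on $X$ from the left. Choose $\xi'\in X_*(T)$ with $\bar\xi+\bar\xi'=e$ and $\langle\alpha,\xi'\rangle\geq2$ for all simple roots $\alpha$. Let $\overline X$ and $\overline{X'}$ be the affine closures of $X$ and of $X'=N\bs L$. They are of finite type, because $k[U\bs L]$ and $k[N\bs L]$ are finitely generated and $H$ is reductive.

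Let $\cY$ be the stack of pairs $(\cE,s)$ of the following kind. Here $\cE$ is an $L$-torsor on $\PP^1$, and $s\colon\cE|_{\Aff^1}\to\overline X$ is an equivariant map such that $t^{-\xi}s$ extends near $\infty$ to a map into $X$. This stack is of finite type over $\Bun_L$. Let $\cY^\circ$ be the open part where $s$ lands in $X$. Trivialize $\cE$ generically so that $s=x_0$. A point of $\cY^\circ$ then has local frames $g_x\in r_xK_x$ for $x\in\Aff^1$ and $g_\infty\in r_\infty t^\xi K_\infty$, with $r_x\in R(F_x)$. By the residue theorem and the choice of $\xi$, the formula
\[
f_R=\sum_{x\in\PP^1}\Res_x\chi(r_x)\,dt
\]
defines a function on $\cY^\circ$. Let $\mathcal W$ be the Artin--Schreier sheaf of $f_R$.

Similarly, let $\cY'$ classify points $x_1,x_2\in\Aff^1$, modifications $\cE_0\dashrightarrow\cE_1\dashrightarrow\cE_2$ at these points bounded by $\lambda_1,\lambda_2$, and a map $s'$ on $\cE_2$. The map $s'$ is defined as above, with $X'$ and $-\xi'$ in place of $X$ and $\xi$. On $\cY'^\circ$ we have a function $f_N$. Let $\mathcal W'$ be its Artin--Schreier sheaf, tensored with the intersection complexes of the two affine Schubert varieties. With the complexes starting in degree zero, their trace functions are $q^{\langle\rho,\lambda_j\rangle}h_{\lambda_j}$.

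The functions $Q_i(xg^{-1})$ on $X\times X'$ extend to $\overline X\times\overline{X'}$. The locus where none of them vanishes is $T_0\times L$; we call it the transversal locus. Let $\overline Z\subset\cY\times_{\Bun_L}\cY'$ be the open part where $(t^{-\xi}s,t^{\xi'}s')$ is transversal at $\infty$. The fibre product identifies $\cE$ with $\cE_0$. Let $Z\subset\overline Z$ be the part lying over $\cY^\circ\times\cY'^\circ$. The relative position of $s$ and $s'$ is an element $a$ of the above form, so we obtain a map $\pi\colon\overline Z\to\cB$.

\textbf{Step 1: $\pi$ is proper.} Away from the $x_j$ and the zeros of the $A_i$, transversality trivializes the torsors, and it also fixes them at $\infty$. The regularity of $s$ and $s'$ at the remaining points is a closed condition. So $\overline Z$ is closed in an iterated Beilinson--Drinfeld Grassmannian over $\cB$, which is ind-proper.

It remains to see that $\overline Z$ is quasi-compact. At $x\in\Aff^1$ the frame of $\cE_2$ lies in $N(F_x)\varpi^{-\eta_x}K_x$, where $\eta_x$ is a sum of positive coroots. The regularity of $Q_i$ on $\overline X$ gives $\langle\omega_i,\eta_x\rangle\leq\val_xA_i$. Thus $\sum\eta_x$ is bounded. So $\cE_2$ has a Borel reduction of bounded degree, and lies in a quasi-compact part of $\Bun_L$.

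\textbf{Step 2: $\mathcal W$ and $\mathcal W'$ are clean.} This means that their $!$- and $*$-extensions to $\cY$ and $\cY'$ agree. The argument is that of \cite{FGV}. After adding a trivialization of the $R$-structure near $\infty$, we can reglue at $\infty$ by elements of $R(F_\infty)$. For a family of such elements parametrized by an affine space $\Gamma$, a finite jet of the trivialization suffices. We obtain a smooth cover $\widetilde\cY\to\cY$ and a smooth regluing map $\Gamma\times\widetilde\cY\to\cY$. This map preserves the open part, and regluing by $r$ adds $\Res_\infty\chi(r)\,dt$ to $f_R$.

Let $y$ be a geometric point outside $\cY^\circ$, with frames $g_x$. For some $x$ we have $g_x\in R(F_x)\varpi^{-\nu}K_x$, with $\nu\neq0$ as in Lemma \ref{Cartan}. The $Q_i$ are integral at $x_0\varpi^{-\nu}$, so $-\nu\in\N^r$. Therefore $\nu$ is not dominant. Consider the $\bar k[t]$-lattice of those $Y\in\mathfrak u(\bar k(t))$ that lie in $\Ad(g_x)\mathfrak l(\oo_x)$ for all $x\in\Aff^1$. By Lemma \ref{Cartan}, its image under $\chi$ is not contained in $\bar k[t]$. So it contains an element $Y$ with $\Res_\infty\chi(Y)\,dt\neq0$.

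Regluing by $\exp(cY)$, for $c\in\Aff^1$, does not move $y$, because $\exp(cY)$ is an automorphism of $y$ over $\Aff^1$. By smooth base change, the stalk at $y$ of the $*$-extension, viewed as a constant complex on the $c$-line, is isomorphic to its twist by a non-trivial Artin--Schreier sheaf. So this stalk is zero.

The same proof applies to $N$, since a non-zero $\eta_x$ pairs positively with some simple root. The modifications contribute a locally trivial fibration, which does not affect cleanness.

\textbf{Step 3: the two structures are in general position.} Let $z$ be a geometric point of $\overline Z$. Transversality trivializes the $R$- and $N$-structures canonically near $\infty$. Consider the tangent vectors to regluing along the root subgroups of $U$, $H$ and $N$. We claim that they span $H^1(\PP^1,\mathfrak l_{\cE})$.

Suppose that $\phi\in H^0(\PP^1,\mathfrak l^*_\cE\otimes\Omega^1)$ annihilates all of them. Extend the generic Borel reduction given by $s'$ to a Borel reduction of $\cE$. Since $\phi$ kills $\mathfrak n$, its restriction to $\mathfrak t+\mathfrak n$ is a section of $\mathfrak t^*\otimes\Omega^1$. On $\PP^1$ such a section is zero. Near $\infty$ the algebra $\mathfrak l$ is spanned by $\mathfrak t+\mathfrak n$ and the root spaces of $U$ and $H$. Hence $\phi=0$, and the claim follows by Serre duality.

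Choose an affine space $\Gamma$ parametrizing finite products of such regluings, with the identity at $0$, whose tangent space at $0$ surjects onto $H^1$. Regluing the two structures separately gives a map
\[
\Theta\colon\Gamma\times\overline Z\to\cY\times\cY' .
\]
This map is smooth at $(0,z)$. Indeed, consider a lifting problem along a small extension of Artin local rings, with kernel $I$. Lift the point of $\Gamma$ arbitrarily and undo the regluing. We get points of $\cY$ and $\cY'$ whose $L$-torsors differ by a class in $H^1\otimes I$. Changing the lift in $\Gamma$ kills this class, and we then have a point of $\overline Z$. Its canonical trivializations differ from those we used by infinitesimal elements with coefficients in $I$. These commute with the regluing, which is trivial modulo the maximal ideal. So this point solves the lifting problem.

\textbf{Step 4.} The pullback $\Theta^*(\mathcal W\boxtimes\mathcal W')$ is the external product of a rank one local system on $\Gamma$ with $\mathcal W\otimes\mathcal W'$ on $Z$. By Steps 2 and 3, the complex $\mathcal W\otimes\mathcal W'$ is clean on $\overline Z$. After the shift and twist $[\dim Z](\dim Z/2)$, its Verdier dual is the same complex formed with $\psi^{-1}$. By Step 1, the trace function of its direct image on $\cB$ is self-dual.

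Finally, Step 3 and Riemann--Roch give
\[
\dim Z=\dim\cY^\circ+\dim\cY'^\circ-\dim\Bun_L=r+2+\langle2\rho,\xi+\xi'+\lambda_1+\lambda_2\rangle .
\]
We also have $\prod_{x\in\Aff^1}\delta_x^{1/2}(a)=q^{-|e|}=q^{-\langle\rho,\xi+\xi'\rangle}$. By \eqref{Oh}, the trace function is therefore $\pm\cF$.
\end{proof}

\section{The fundamental lemma}

\subsection{Positive characteristic}

\begin{lem}\label{Katz}
If $\cF$ is self-dual and $\sum_{\cB(k')}|\cF|^2\to0$ as $\kappa\to\infty$, then $\cF=0$.
\end{lem}

\begin{proof}
Write the class as an integral combination of simple perverse sheaves. Suppose that it is non-zero, and let $w$ be the largest weight that occurs. The trace functions of distinct simple perverse sheaves of weight zero are orthogonal in Ces\`aro mean over $\kappa$, and each has positive mean square \cite[\S1.7]{Katz}. Hence $\limsup q^{-w}\sum|\cF|^2>0$, and so $w<0$. The same argument for the dual class shows that all weights are positive, which is a contradiction.
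\end{proof}

Let $b_L$ be the map from the Hecke algebra of $L$ to that of $G_0$ given by restricting Satake transforms to $\widehat T_0$.

\begin{prop}\label{FLL}
Over $k((\varpi))$ we have $O(a,h)=O^0(a,b_L(h))$ for all $a$ and $h$.
\end{prop}

\begin{proof}
With $m_\nu$ as in Proposition \ref{L2}, define a linear map over each $k'$ by $b'(h_\lambda)=\sum m_\nu(\kappa)h_\nu$. Fix $\lambda_1$ and $\lambda_2$. We claim that
\begin{equation}\label{claim}
O\Big(a,\prod_{j\in\Sigma}h_{\lambda_j}\Big)=O^0\Big(a,\prod_{j\in\Sigma}b'(h_{\lambda_j})\Big)
\end{equation}
for all $k'$ and all $\Sigma\subset\{1,2\}$. Put $d=\val a+\sum_{j\in\Sigma}\bar\lambda_j$. Both sides vanish unless $d\in\N^r$. We use induction on $s=|\Sigma|+|d|$. Lemma \ref{small} covers $s\leq1$.

Let $s\geq2$. Let $\Delta_{\Sigma,d}$ be the difference of the two sides, viewed as a function of the unit part of $a$. By Proposition \ref{L2}, $\|\Delta_{\Sigma,d}\|^2$ is $o(q^{-1})$, $o(1)$ or $O(1)$ according as $|\Sigma|$ is $0$, $1$ or $2$. In every case
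\begin{equation}\label{Delta}
q^{1-|\Sigma|}\|\Delta_{\Sigma,d}\|^2\to0 .
\end{equation}

Let $\cF$ be as in \eqref{F}. Define $\cF^0$ in the same way, using $O^0$ and the functions $b'(h_{\lambda_j})$. Proposition \ref{selfdual} shows that both are self-dual. For $\cF^0$ we use that the spaces attached to $\nu_j\in\bar\lambda_j-\N^r$ are closed in $\cB$.

Let $\cB_s\subset\cB$ be the open set where $(t-x_1)(t-x_2)\prod A_i$ has at least $|\mathbf d|+3-s$ distinct roots. By induction, $\cF=\cF^0$ at a point of $\cB_s(k')$ unless this polynomial has a root $x$ of multiplicity $s$. In that case $x$ is rational and all other roots are simple. There are $O(q^{r+3-|\Sigma|+|\mathbf d|-|d|})$ such points with type $(\Sigma,d)$ at $x$. By \eqref{Kl} and Weil's bound, the simple roots contribute $O(q^{|d|-|\mathbf d|})$ to $|\cF-\cF^0|^2$. For large $e$, the jets at $x$ on which $\Delta_{\Sigma,d}$ depends are uniformly distributed as the polynomials $A_i/(t-x)^{d_i}$ vary. Hence
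\[
\sum_{\cB_s(k')}|\cF-\cF^0|^2\ll\sum_{|\Sigma|+|d|=s}q^{1-|\Sigma|}\|\Delta_{\Sigma,d}\|^2 .
\]
By \eqref{Delta} and Lemma \ref{Katz}, $\cF=\cF^0$ on $\cB_s$.

Now fix $k'$, a type $(\Sigma,d)$ and a jet at $x=0$. By Dirichlet's theorem for polynomials, they are realized by a point of $\cB_s(k')$ once $e$ is large. The factors at the simple roots agree on the two sides. They are non-zero, since a Kloosterman sum is congruent to $-1$ modulo the prime above the characteristic. Cancelling them proves \eqref{claim}.

The functions $O^0(\cdot,h_\nu)$ are linearly independent, by Lemma \ref{small}. So \eqref{claim} shows that $b'$ is a ring homomorphism and that $O(a,h)=O^0(a,b'(h))$.

It remains to identify $b'$. Fix $d$ and $h$, and take $\lambda$ far from the walls. By \eqref{CS}, $O(\varpi^{d-\bar\lambda},h_\lambda)$ is a number $c(d)$ independent of $\lambda$. The function $c$ is supported on $\N^r$, and $c(0)=1$. Let $n(\eta)$ and $n'(\eta)$ be the coefficients of the Satake transforms of $h$ and $b'(h)$. Brauer's formula $hh_\lambda=\sum n(\eta)h_{\lambda+\eta}$ gives
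\[
O(\varpi^{d-\bar\lambda},hh_\lambda)=\sum n(\eta)\,c(d+\bar\eta).
\]
On the side of $G_0$, only those terms $h_\nu$ of $b'(h_\lambda)$ contribute for which $\bar\lambda-\nu$ is bounded. Brauer's formula and \eqref{CS} apply to each of them, and give
\[
O^0(\varpi^{d-\bar\lambda},b'(h)b'(h_\lambda))=\sum n'(\eta)\,O^0(\varpi^{d+\eta-\bar\lambda},b'(h_\lambda))=\sum n'(\eta)\,c(d+\eta).
\]
The generating series of $c$ is invertible, so $b'(h)=b_L(h)$.
\end{proof}

\subsection{Characteristic zero}
Proposition \ref{FLL} holds for every additive character of conductor $\oo$. To see this, replace $\psi(x)$ by $\psi(ux)$ with $u\in\oo^\times$. Conjugate by the element of the adjoint torus on which the single simple roots are $u$ and the others are $1$. This restores the character of $R$. The character of $N$ now has coefficient $u^2$ on each single root and $u$ on the other simple roots. Elements of the adjoint torus killed by all $\gamma_i$ preserve $(R,\chi)$. So we may replace the character of $N$ by $\chi\circ\Ad(t)$, where $t=2\rho^\vee_{G_0}(u)\in T_0(\oo)$. The net effect is to replace $a$ by $at^{-1}$, and the effect for $G_0$ is the same.

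By \eqref{CS}, both $O(a,h_\lambda)$ and $O^0(a,h_\nu)$ are integrals of motivic exponential functions, with $a$ and $\lambda$ or $\nu$ as parameters. The coefficient of $h_\nu$ in $b_L(h_\lambda)$ is a signed count of Presburger sets, by the formulas of Weyl and Kostant. The class of motivic exponential functions is stable under integration \cite{CGH}. Thus $O(a,h_\lambda)-O^0(a,b_L(h_\lambda))$ is a single such function of $(a,\lambda)$.

The transfer principle of Cluckers and Loeser \cite{CL} says that, in large residue characteristic, the vanishing of such a function for all additive characters of the given conductor depends only on the residue field. Hence Proposition \ref{FLL} holds over $\Q_p$ for all large $p$, with a bound independent of $h$.

\subsection{From $L$ to $G$}
We restore the subscripts. We first describe the root exchange of \cite{GGS}, which will be used again in Section 6.

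Let $E$ be $N$ or $U$, with its grading $\g_i$ and nilpotent element $\mathsf f$. Take a cocharacter preserving both, and write $\g_{i,j}$ for the part of $\g_i$ of weight $j$. For $s\geq0$ put
\[
E_s=\exp\bigoplus_{i+sj>1/2}\g_{i,j}.
\]
Pairing with $\mathsf f$ defines a character $\chi$ of $E_s$. We have $E_0=E$. For large $s$, the Lie algebra of $E_s$ consists of all $\g_{i,j}$ with $j>0$ and the $\g_{i,0}$ with $i\geq1$.

At a critical value of $s$, let $Y^+$ and $Y^-$ be the sums of the $\g_{i,j}$ with $i+sj=1/2$ and with $j>0$ or $j<0$ respectively. The group is $E_-=E_s\exp Y^-$ just before this value and $E_+=E_s\exp Y^+$ just after it. Both $Y^+$ and $Y^-$ normalize $(E_s,\chi)$. Since $Y^-\subset\g_{\geq1}$, the pairing $\chi([\cdot,\cdot])$ embeds $Y^-$ in the dual of $Y^+$.

\begin{proof}[Proof of Theorem \ref{FL}]
Let $V$ be the unipotent group on which $\mu$ has positive weights. A subscript $V$ denotes intersection with $V$. We first show that
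\begin{equation}\label{exchange}
\int_{E_V\bs V}w_E(vg)\,dv=w_{E_LV}(g)\qquad(E=N,U).
\end{equation}
Apply root exchange with $\mu$. At a critical value, $w_{E_-}$ is the sum of the left translates of $w_{E_s}$ by $\exp y$, for $y\in Y^-(F)/Y^-(\oo)$. Integrate one translate over $Y^+(F)$. The result is $(E_+,\psi\circ\chi)$-equivariant and supported on $E_+(F)\exp(y)K$. Right invariance under $Y^+(\oo)$ forces it to vanish unless $y$ is integral. So integration over $Y^+$ carries $w_{E_-}$ to $w_{E_+}$. Composing these steps gives \eqref{exchange}. All the integrands have compact support, because $E\bs G$ is quasi-affine.

Let $h^L$ be the normalized constant term of $h$ along $V$, and let $l\in L(F)$. From \eqref{exchange} we obtain
\begin{align*}
\int_{N_V\bs V}(w_N*h)(vl)\,dv&=\delta_V^{1/2}(l)\,(w_{N_L}*h^L)(l),\\
\int_{R_V\bs V}w_R(vl)\,dv&=\delta_V^{1/2}(l)\,\epsilon(l)\,w_{R_L}(l).
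\end{align*}
For the second formula, use the Iwasawa decomposition of $H$ to write $w_R$ as a sum of translates of $w_U$ by $H_LH_V$. Equivariance shows that $\epsilon=\delta_V^{1/2}\delta_{R_V}^{-1}$ on $H_L(F)$.

To compute $\epsilon$, let $\eta^+$ and $\eta^-$ be the sums of the roots in $\mathfrak n$ that are positive and negative on $\mu$. Then
\[
\det\mathfrak v=2\rho_M+\eta^+-\eta^-,\qquad\det\mathfrak n=2\rho_L+\eta^++\eta^- .
\]
On $T_H$ we have $\eta^++\eta^-=0$. We also have $\det\mathfrak r_V=2\rho_M-\eta^-$ there, because $\mathfrak r\cong\mathfrak m_0\oplus\mathfrak n^-$ as a $T_H$-module. So we may take $\epsilon=|\rho_M|^{-1}$, which is a character of $L(F)$. On $T_0\subset L^{\mathrm{der}}$ both $\det\mathfrak v$ and $\rho_M$ are trivial. Hence $\eta^+=\eta^-$ and $\delta_P^{1/2}=\delta_{TN_L}^{1/2}\delta_{N_V}$ on $T_0$.

Since $\mathfrak v=\mathfrak r_V\oplus\mathfrak n_V$, the map $V\to(R_V\bs V)\times(N_V\bs V)$ is an isomorphism. Write $g=vlk$ in \eqref{Oh}. The integral over $V$ then factors into the two integrals above, evaluated at $l$ and $al$, with Jacobian $\delta_{N_V}(a)^{-1}$. It follows that $O(a,h)$ for $G$ equals $O(a,\epsilon h^L)$ for $L$. Finally $b_L(\epsilon h^L)=b(h)$, because the longest element of the Weyl group of $M$ fixes $\widehat T_0$ and changes the sign of $\rho_M$. Section 5.2 completes the proof.
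\end{proof}

\section{Comparison of the trace formulas}

Let $S$ be a finite set of places containing $\infty$, such that Theorem \ref{FL} holds outside $S$. Let $\Phi=\bigotimes\Phi_v$ be a test function with $\Phi_p=w_R$ for $p\notin S$. Put
\[
\theta_\Phi(g)=\sum_{x\in X(\Q)}\Phi(xg),\qquad W(f)=W_\chi(f,1),
\]
where each $x$ is lifted to a rational point of the $\Ga$-torsor. We make the same definitions for $G_0$, where $\theta_\Phi$ is a compactly supported Poincar\'e series. At a fixed level, $\|\cdot\|_k$ denotes the $L^2$-Sobolev norm of order $k$. The functional $W$ is continuous for some $\|\cdot\|_k$.

\subsection{Square integrability}

\begin{prop}\label{theta}
The function $\theta_\Phi$ and all its derivatives lie in $L^2(G(\Q)\bs G(\A))$, and they depend continuously on $\Phi_\infty$.
\end{prop}

\begin{proof}
The $G(\Q)$-orbits on $X(\Q)$ have representatives $x$ in $(H\bs D)(\Q)$, and they are finite in number by the Hasse principle for $H$. The stabilizer of $x$ is $H_xU$, where $H_x$ fixes an invertible element of $J$. It carries a character $\chi$ that is geometrically conjugate to the original one. For a unipotent group $E$ with character $\chi$, let $f_E$ be the corresponding Fourier coefficient of $f$. By unfolding, it suffices to bound the integral of $|f_U|$ over $H_x(\Q)\bs H_x(\A)$ by some $\|f\|_k$.

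This is clear if $H_x$ is anisotropic. Otherwise $H_x$ has rank one, since $C$ is definite. Its split cocharacter $\lambda$ is conjugate in $D$ to $\operatorname{diag}(y,1,y^{-1})$. For a module $\mathfrak e$ let $\mathrm{wt}(\mathfrak e)$ be the sum of the positive weights of $\lambda$. With $m=\dim C$ we have $\mathrm{wt}(\mathfrak h_x)=m+2(m-1)$ and $\mathrm{wt}(\mathfrak d)=4m$. Since $m>2$, we have $2m<3m-2$. It is therefore enough to prove that
\begin{equation}\label{cusp}
|f_U(\lambda(y))|\ll y^{2m}\|f\|_k\qquad(y\geq1).
\end{equation}

Apply root exchange to $E=U$ and $\lambda$. For large $s$, Sobolev's inequality on a Siegel set gives $|f_{E_s}(\lambda(y))|\ll y^{\mathrm{wt}(\g)/2}\|f\|_k$. At a critical value, Fourier expansion along $Y^+$ gives
\[
f_{E_-}(\lambda(y))=y^{-w}\sum_\beta\int_{Y^-(\A)}f_{E_+,\beta}(\lambda(y)\exp z)\,dz .
\]
Here $-w$ is the sum of the weights on $Y^-$. The index $\beta$ runs over the rational points of a $\lambda$-stable complement to $Y^-$ in the dual of $Y^+$, and it twists the character of $E_+$.

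The level confines $\beta$ to a lattice and the finite part of $z$ to a compact set. Under right translation by $Y^+(\R)$, the integrand transforms by the character with frequency $\beta\circ\Ad\lambda(y)\pm z$. At the cost of differentiating $f$, we therefore gain any power of $(1+y|\beta|+|z_\infty|)^{-1}$. The terms with $\beta\neq0$ decay faster than any power of $y$. In the term $\beta=0$, a fixed Sobolev norm of the translate of $f$ by $\exp z$ grows polynomially in $z_\infty$, and this growth is absorbed. Thus a bound $y^c$ for $f_{E_+}$ gives a bound $y^{c-w}$ for $f_{E_-}$, with a larger $k$.

The weights on $\mathfrak u$ are symmetric about zero. So the total saving is $\mathrm{wt}(\mathfrak u)$, and $\mathrm{wt}(\g)/2-\mathrm{wt}(\mathfrak u)=\mathrm{wt}(\mathfrak d)/2$. This proves \eqref{cusp}.
\end{proof}

\subsection{The real place}
Let $\cZ$ be the centre of the enveloping algebra of $\g_\C$. We also write $b$ for the homomorphism from $\cZ$ to the corresponding algebra of $G_0$ that is dual to $\nu\mapsto\nu+\rho_M$. The target is finite over its image.

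\begin{lem}\label{Toda}
For each $z\in\cZ$ there is a differential operator $\varphi\mapsto z\cdot\varphi$ on $T_0(\R)$ such that
\[
O(z\Phi)=z\cdot O(\Phi),\qquad O^0(b(z)\Phi^0)=z\cdot O^0(\Phi^0)
\]
for all regular $\Phi$ and $\Phi^0$. In logarithmic coordinates, its coefficients are polynomials in the $\gamma_i^{-1}$.
\end{lem}

\begin{proof}
By transposition we may compute on the functions $\varphi(a)\delta^{-1/2}(a)\psi(\chi(n))$, with left character $\psi^{-1}\circ\chi$. The computation is algebraic. Let $Y$ have negative relative weight $-\beta$. If $Y\in\mathfrak u$, it acts at $a$ by a multiple of $a^{-\beta}\chi(Y)$. If $Y\in\mathfrak d$, it acts as $-a^{-2\beta}\theta(Y)$. By the Poincar\'e--Birkhoff--Witt theorem, each side gives an operator of the stated form. Its constant coefficient part is the Harish-Chandra image of $b(z)$.

Consider the Casimir element. Only the simple roots of $L$ contribute to the remaining terms. By \eqref{sign}, a single root contributes $-4\pi^2(\gamma_i,\gamma_i)\gamma_i^{-1}$. For a double index, $\theta$ sends the root vector of $-\alpha$ to minus that of $\alpha'$. The two roots together contribute $-4\pi^2\cdot2(\alpha,\alpha)\gamma_i^{-1}$, which is the same expression. So the two Casimir operators agree.

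For general $z$, the difference of the two operators has the form $\sum_{\eta\neq0}a^{-\eta}p_\eta(\partial)$ and commutes with the Casimir operator. A term with $\eta$ minimal must commute with the flat Laplacian, which forces $p_\eta=0$.
\end{proof}

\subsection{The spectral identity}
Say that $\Phi$ and $\Phi^0$ \emph{match} if, for every $v\in S$, they are regular at $v$ and have the same orbital integral $\varphi_v$. Let $\mathbf c$ be a character of the spherical Hecke algebra of $G$ outside $S$, and let $\Lambda$ be a character of $\cZ$. Both algebras act on forms on $G_0$ through $b$. On either group, let $\pr_{\mathbf c}$ and $\pr_{\mathbf c,\Lambda}$ be the orthogonal projections onto the corresponding eigenspaces in $L^2$. These eigenspaces lie in the discrete spectrum. Indeed, along a family of Eisenstein series the Satake parameter at a given prime is analytic and non-constant, and the map dual to $b$ is finite.

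\begin{prop}\label{identity}
If $\Phi$ and $\Phi^0$ match, then $W(\pr_{\mathbf c,\Lambda}\theta_\Phi)=W(\pr_{\mathbf c,\Lambda}\theta_{\Phi^0})$.
\end{prop}

\begin{proof}
Only the open orbit contributes to $W(h\theta_\Phi)$. By unfolding and the product formula,
\[
W(h\theta_\Phi)=\sum_{a\in T_0(\Q)}\prod_{v\in S}\varphi_v(a)\prod_{p\notin S}O(a,h_p).
\]
Theorem \ref{FL} gives $W(h\theta_\Phi)=W(b(h)\theta_{\Phi^0})$. The map $b$ respects adjoints. By the Stone--Weierstrass theorem, there are Hecke operators that are uniformly bounded on the two spectra and converge pointwise there to the indicator function of $\mathbf c$. They commute with derivatives. By Proposition \ref{theta} and the spectral theorem,
\begin{equation}\label{Hecke}
W(\pr_{\mathbf c}\theta_\Phi)=W(\pr_{\mathbf c}\theta_{\Phi^0}).
\end{equation}

It remains to separate the infinitesimal characters, of which there may be infinitely many. Fix the test functions at the finite places. Fix a component of $T_0(\R)$, and identify it with $\R^r$ by logarithms. The difference of the two sides in the proposition depends only on $\varphi=\varphi_\infty$; call it $\cD_\Lambda(\varphi)$. We have $\sum_\Lambda\cD_\Lambda=0$ by \eqref{Hecke}, and $\cD_\Lambda(z\cdot\varphi)=\Lambda(z)\cD_\Lambda(\varphi)$ by Lemma \ref{Toda}.

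Choose $\Phi_\infty$ to be $\delta^{-1/2}\varphi$ times a fixed function on $N(\R)$, and choose $\Phi^0_\infty$ likewise. Cover the supports by translates of a fixed compact set. If $\varphi$ is supported in the ball of radius $y$, Proposition \ref{theta} gives
\begin{equation}\label{growth}
\|\theta_\Phi\|_k+\|\theta_{\Phi^0}\|_k\ll e^{c_1y}\|\varphi\|_{C^{k'}} .
\end{equation}

Let $\Omega=\sum z_jz_j^*$, where the $z_j$ generate $\cZ$. For any bound $B$, only finitely many $\Lambda$ with $\Lambda(\Omega)\leq B$ occur in the two discrete spectra at the given level. This follows from \cite{Mul}, since a bound on the infinitesimal character bounds the lowest $K_\infty$-type.

Let $\beta$ be smooth, with compact support in the open cone where all $|\gamma_i|>1$. Let $\beta_n$ be its $n$-fold convolution. We claim that for $z\in\cZ$,
\begin{equation}\label{powers}
\|\Omega^nz\cdot\beta_n\|_{C^{k'}}\ll_zc_2^n,
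\end{equation}
with $c_2$ independent of $z$. Indeed, $\Omega^n$ expands into exponentially many terms of the form $a^{-\eta}\prod_{j\leq n}p_j(\partial-\eta_j)$. Here the $p_j$ come from a finite list, and the $\eta_j$ have height at most the height $u$ of $\eta$. Apply one factor to each copy of $\beta$. On the support of $\beta_n$ we have $|a^{-\eta}|\leq e^{-c_3nu}$. So the term is at most $\big(c_4(1+u)^{c_5}e^{-c_3u}\big)^n$, and the base is bounded in $u$. The operator $z$ and the further $k'$ derivatives cost a power of $n$. This proves \eqref{powers}.

Fix $\Lambda$ and take $B>\Lambda(\Omega)$. Choose $z$ with $\Lambda(z)=1$ that is killed by the other occurring characters $\Lambda'$ with $\Lambda'(\Omega)\leq B$. Then
\[
\cD_\Lambda(\beta_n)=-\sum_{\Lambda'(\Omega)>B}\Lambda'(\Omega)^{-n}\,\cD_{\Lambda'}(\Omega^nz\cdot\beta_n).
\]
On this part of either spectrum, $\Omega^{-n}$ has norm at most $B^{-n}$ in every Sobolev space. By \eqref{growth} and \eqref{powers}, $\cD_\Lambda(\beta_n)\ll_B(c_6/B)^n$, with $c_6$ independent of $B$. So $\cD_\Lambda(\beta_n)$ decays faster than any exponential.

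On the other hand, $\cD_\Lambda$ is annihilated by an ideal of finite codimension in the algebra of quantum Toda operators of $G_0$. This system has regular singularities along $\gamma_i^{-1}=0$; see \cite{GW}. Hence $\cD_\Lambda$ is given in the cone by a convergent series $\sum e^{\nu(x)}p_\nu(x)$. The polynomials $p_\nu$ have bounded degree, and $\nu$ runs over a finite set minus sums of the $\gamma_i$.

Suppose that some $p_\nu$ is non-zero. Up to an error that decays at any prescribed exponential rate, $\cD_\Lambda(\beta_n)$ is a finite sum of terms $\widehat\beta(\nu)^n$ times polynomials in $n$, where $\widehat\beta$ is the Laplace transform. For generic $\beta$ with a given support, these finitely many numbers $\widehat\beta(\nu)$ are distinct and non-zero, and the polynomial attached to a non-zero $p_\nu$ is non-zero. This contradicts the decay. So $\cD_\Lambda$ vanishes in the cone. It is analytic, so it vanishes on the whole component.
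\end{proof}

\section{Main Theorem}

Let $\sigma$ be as in Theorem \ref{main}. After conjugating by a rational point of the adjoint torus, we may assume that $W$ is non-zero on $\sigma$. This changes neither the hypotheses nor the conclusions. Enlarge $S$ so that $\sigma$ is unramified outside $S$. Let $\mathbf c$ be the character with parameters $t_p\,p^{\rho_M}$, and put $\Lambda=\nu_\infty+\rho_M$.

\subsection{Existence of the lift}

\begin{prop}\label{nonvanishing}
There is a test function $\Phi^0$, regular at every place of $S$, with $W(\pr_{\mathbf c,\Lambda}\theta_{\Phi^0})\neq0$.
\end{prop}

\begin{proof}
Decompose the eigenspace into irreducible representations $\tau$ of $\prod_{v\in S}G_0(\Q_v)$. Only finitely many occur at a given level, each with finite multiplicity. By the uniqueness of Whittaker models,
\begin{equation}\label{spectral}
W(\pr_{\mathbf c,\Lambda}\theta_{\Phi^0})=\sum_\tau m(\tau)\prod_{v\in S}\mathsf W_{\tau_v}\big(\vartheta_{\tau_v}(\Phi^0_v)\big).
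\end{equation}
Here $\tau$ is generic, $\mathsf W_{\tau_v}$ is its Whittaker functional, and $\vartheta_{\tau_v}$ is a non-zero equivariant map from test functions to $\tau_v$.

In types $A_2$, $B_3$ and $F_4$ the coweight $\rho^\vee$ lies in the coroot lattice. So $G_0(\Z)$ contains the element $w_0\rho^\vee(-1)$, which carries $(N_0,\chi)$ to $(N_0^-,-\chi)$. It follows that $m(\tau)$ is a non-zero multiple of the squared norm of $W$ on the multiplicity space. By the Casselman--Shalika formula outside $S$, we get $m(\sigma_S)\neq0$.

Let $p\in S$ be finite. The non-open Bruhat cells contribute nothing to the $N_0$-coinvariants of the space of test functions, because $\chi$ is non-degenerate. The Jacquet module of $\sigma_p$ along $N_0$ is non-zero by hypothesis. So we can choose a regular $\Phi_p^0$ such that $v=\vartheta_{\sigma_p}(\Phi^0_p)$ has non-zero image in it.

We claim that $\mathsf W_{\sigma_p}(tv)$ is non-zero for some $t\in T_0(\Q_p)$ with all $|\gamma_i(t)|$ as small as we like. Consider the smooth functionals $u\mapsto\mathsf W_{\sigma_p}(t'e_{K'}u)$, where $t'\in T_0(\Q_p)$ and $e_{K'}$ is the average over a sufficiently small congruence subgroup. By the same Bruhat argument, they span the Jacquet module of $\sigma_p^\vee$ along $N_0^-$. By the Iwahori factorization of $K'$, such a functional takes the value $\mathsf W_{\sigma_p}(t'tv)$ at $tv$. The claim now follows from Casselman's pairing between opposite Jacquet modules \cite{Cas}.

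Translate $\Phi_p^0$ by such elements $t$. It remains regular, and the finite set of contributing $\tau$ does not grow. For small $|\gamma_i(t)|$, the factor at $p$ in \eqref{spectral} is an exponential polynomial in $t$, with exponents in the Jacquet module of $\tau_p$. Different $\tau_p$ have no common exponent, since a principal series has only one generic constituent for a given character.

Suppose that \eqref{spectral} vanishes for all regular test functions. By the above, we may separate the terms with $\tau_p=\sigma_p$ for all finite $p\in S$. We find that the remaining finite sum $\sum m(\tau)\mathsf W_{\tau_\infty}\circ\vartheta_{\tau_\infty}$ vanishes on the open Bruhat cell of $G_0(\R)$. This distribution is equivariant on both sides for non-degenerate characters, and it is an eigendistribution of the Casimir element. By Shalika's theorem \cite[\S2]{Sha}, such a distribution is zero if it vanishes on the open cell. But the distributions attached to inequivalent $\tau_\infty$ are linearly independent, and $m(\sigma_S)\neq0$. This is a contradiction.
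\end{proof}

Choose $\Phi$ matching this $\Phi^0$. Proposition \ref{identity} gives $W(\pr_{\mathbf c,\Lambda}\theta_\Phi)\neq0$. So there is an irreducible $\Pi\subset L^2(G(\Q)\bs G(\A))$, with Hecke character $\mathbf c$ and infinitesimal character $\Lambda$, on which $W_\chi$ is non-zero. It can be chosen not orthogonal to $\theta_\Phi$, so it also has a non-zero $\psi$-twisted period over one of the groups $H_xU$. The real part of the exponent of $\Pi_p$ has the non-zero component $\rho_M$ orthogonal to $\widehat T_0$. Hence $\Pi_p$ is not tempered for $p\notin S$. This proves part (1) of Theorem \ref{main}.

\subsection{Cuspidality}
Since $C$ is definite, $P$ is a minimal parabolic subgroup over $\R$. Embed the Harish-Chandra module of $\Pi_\infty$ in a principal series induced from $P(\R)$. Its infinitesimal character is $\nu+\eta+\rho_M$, where $\eta$ is a dominant weight of $M_0$ and $\nu$ is the continuous parameter. If $\nu_\infty$ is purely imaginary, comparing the lengths of the real parts gives
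\[
\|\operatorname{Re}\nu\|^2+\|\eta+\rho_M\|^2=\|\rho_M\|^2 .
\]
Thus $\eta=0$ and $\operatorname{Re}\nu=0$, and $\Pi_\infty$ is tempered. By Wallach's theorem \cite{Wal}, a square integrable automorphic representation with tempered archimedean component is cuspidal. This proves part (2).

\subsection{Fourier coefficients of the lift}
Let $\ell$ be non-degenerate and let $p\notin S$. The representation $\Pi_p$ is the spherical constituent of the representation induced from the character of $P(\Q_p)$ given by $t_p$. We show that this induced representation has at most one $(N,\psi\circ\ell)$-equivariant functional, up to scalars. By \cite[\S6]{BZ}, it suffices to show that only the open $N$-orbit on $P\bs G$ can support one.

Let $\mathsf f\in\mathfrak n^-$ represent $\ell$. Over an algebraic closure $\ell$ is conjugate to $\chi$. So $\mathsf f$ is even, and the opposite parabolic $P^-$ is its Jacobson--Morozov parabolic. Let $P'$, with unipotent radical $N'$, be a conjugate of $P$ such that $\ell$ vanishes on $N\cap P'$. Then $\mathfrak n'$ meets $\mathsf f+\mathfrak p$. The space $\mathfrak n'$ lies in the closure of the orbit of $\mathsf f$. The space $\mathsf f+\mathfrak p$ is the $N$-saturation of the Slodowy slice, and the slice meets that closure only in $\mathsf f$. So after conjugating by $N$ we have $\mathsf f\in\mathfrak n'$. The Jacobson--Morozov resolution is an isomorphism over the orbit of $\mathsf f$, and therefore $P'=P^-$, as required.

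The twisted Jacquet functor is exact, so $\Pi_p$ also has at most one such functional. This gives the Euler product. The group $M_\ell$ is simply connected and $\ell$ spans a line in each copy of $C$, so $M_\ell$ is $\operatorname{Aut}(C)$ or $\SL_1(C)$ over $\Q_p$. It is split there, so $M_\ell(\Q_p)$ is perfect and fixes the functional. Hence, for $f$ in $\Pi$, the function $m\mapsto W_\ell(f,mg)$ on $M_\ell(\A)$ is invariant under $M_\ell(\Q_p)$. It is also left invariant under $M_\ell(\Q)$. By strong approximation it is constant. This proves part (3), and completes the proof of Theorem \ref{main}. \qed

\end{document}
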